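\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\usepackage{hyperref}

\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\un}{\mathbf{1}}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Infinite depth in amenable subfactors]{On the group theoretic origin of infinite depth in amenable subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
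We consider irreducible subfactors of finite index with amenable principal graph. We show that each of them is obtained from a single subfactor of finite depth by attaching subfactors of group type below and above. In particular the depth is finite unless the index is divisible by a prime number. The underlying result concerns arbitrary finitely generated amenable C$^*$-tensor categories: such a category is a fusion category unless its Drinfeld center has a nontrivial ind-object on whose tensor powers the braid groups act through the symmetric groups.
\end{abstract}

\maketitle

\section{Introduction}

A finite factorial representation of the infinite symmetric group gives a subfactor, generated by the stabilizer of a point. Yamashita~\cite{Y} and Gohm--K\"ostler~\cite{GK} determined when it is irreducible. The irreducible examples of finite index turned out to be familiar: they are Wassermann's fixed point subfactors~\cite{Wa} for the groups $\PU(n)$.

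These examples are amenable, which means that the squared norm of the principal graph equals the Jones index~\cite{J}. Popa~\cite{Po1,Po2} proved that amenable hyperfinite subfactors are classified by their standard invariants. This leaves the question of what the amenable standard invariants are. Those of finite depth include many exotic examples. The known examples of infinite depth, on the other hand, all involve a group. It may be a compact group as above, or a discrete amenable group as in the subfactors $R^H \subset R \rtimes K$ of Bisch--Haagerup~\cite{BH}.

It is natural to ask whether a group is always present. Popa's list at index $4$ confirms this in the first case. Liu~\cite{L} and Izumi--Morrison--Penneys~\cite{IMP} analyzed the compositions of $A_3$ and $A_4$ subfactors, and found none of infinite depth besides the free ones. Without amenability the picture is quite different. Wan--Wu~\cite{WW} have realized every number in $[16,\infty)$ as the index of an irreducible hyperfinite subfactor, and Bisch--Nicoara~\cite{BN} have constructed continuous families with the same Temperley--Lieb--Jones invariant.

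In this paper we answer the question for every index, with no assumption on growth. We first produce, from amenability alone, an object of the Drinfeld center whose braiding is a symmetry (Theorem~\ref{thm:main}). It follows that a finitely generated amenable tensor category without such classical symmetry is a fusion category (Theorem~\ref{thm:cat}). Next we show that every irreducible amenable subfactor $N \subset M$ has intermediate subfactors $N \subset P \subset Q \subset M$ such that $P \subset Q$ has finite depth, while $N \subset P$ and $Q \subset M$ are built from compact groups (Theorem~\ref{thm:subf}). Thus the Bisch--Haagerup picture is the general one, once the algebra in the middle is replaced by an inclusion of finite depth. We end with arithmetic criteria for finite depth (Corollaries~\ref{cor:index} and~\ref{cor:position}). For instance, finitely many extensions of index $4\cos^2(\pi/5)$ of a given factor, in any relative position, generate a bimodule category which is either finite or nonamenable.

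Several ingredients come from earlier work. We use the unitary half-braidings of Neshveyev--Yamashita~\cite{NY}, the cocycles of Popa--Shlyakhtenko--Vaes~\cite{PSV} in the form given in~\cite{KRVV}, and M\"uger's notion of centralizer~\cite{Mu}. Harmonic cocycles, and their splitting into finite dimensional and weakly mixing parts, are taken from the work of Shalom~\cite{Sh} and Ozawa~\cite{Oz} on groups. Evaluating a cocycle on its own coefficients, as we do, is analogous to forming Woronowicz's quantum Lie bracket~\cite{Wo}. The main step uses this bracket to move almost invariant vectors to smaller and smaller scales at a summable cost. It is similar in spirit to Moore's argument~\cite{Mo} on F{\o}lner sets of Thompson's group.

\section{Preliminaries}\label{sec:prelim}

Until the end of Section~\ref{sec:main}, $\CC$ is a rigid C$^*$-tensor category whose unit is a direct sum of simple objects $\un_0, \ldots, \un_m$. We write $\CC_{ab} = \un_a \otimes \CC \otimes \un_b$, and assume that $\CC$ is generated by simple objects $Y_i \in \CC_{0i}$ for $1 \le i \le m$. We call $0$ the \emph{root} and the other indices \emph{leaves}. An irreducible subfactor $N \subset M$ gives the case $m = 1$, $Y_1 = {}_N L^2(M)_M$.

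We use standard solutions of the conjugate equations, with dimension $d$ and spherical trace $\Tr$. Put
\[
S = \bigoplus_{i=1}^m (Y_i \oplus \bar Y_i), \qquad w_a = d(\un_a \otimes S).
\]
A \emph{type} is a simple object of some $\CC_{aa}$. It is \emph{short} if it is not a unit and occurs in some $Y_i \otimes \bar Y_i$ or $\bar Y_i \otimes Y_i$.

The category $\CC_{aa}$ is \emph{amenable} if multiplication by each object $U$ has norm $d(U)$ on the $\ell^2$-space of simple objects. This condition does not depend on $a$ and passes to full rigid subcategories. For an irreducible subfactor it is amenability of the principal graph~\cite{HI,Po2}.

\subsection{Representations}

A \emph{representation} is an ind-object $H = \bigoplus_W W \otimes H_W$, where $W$ runs through the types and the $H_W$ are Hilbert spaces, together with a unitary half-braiding $\theta_U \colon U \otimes H \to H \otimes U$. We refer to~\cite[Section 3]{NY}, whose constructions apply unchanged when the unit is not simple. Representations have conjugates and tensor products, and are braided by $c_{E,H} = \theta^H_E$. This braiding is natural in $E$ for all morphisms of ind-objects, whether or not they are intertwiners.

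A subobject of $H$, or its projection, is \emph{finite} if it belongs to $\CC$. A function on types acts on $H$ by scalars on the isotypic components, and $1_W$ denotes the isotypic projection. Such functions commute with $\End(H)$, by which we always mean the endomorphisms of the underlying ind-object. The matrix of $\theta_U$ with respect to types is row and column finite. Hence the ultraproduct of a sequence of representations, taken on the spaces $H_W$, is again a representation.

For a morphism $T \colon H \to H'$ between the underlying objects of two representations, define morphisms $H \otimes S \to H' \otimes S$ by
\[
T_+ = T \otimes 1, \qquad T_- = \theta_S (1 \otimes T) \theta_S^*, \qquad \nabla T = T_+ - T_-.
\]
Thus $T$ is an intertwiner exactly when $\nabla T = 0$. For $x \colon H \otimes S \to H' \otimes S$, let $E_+(x)$ be the right partial trace of $x$ over $S$, and $E_-(x)$ the left partial trace of $\theta_S^* x \theta_S$, both divided by $w_a$ on the component $a$. These are trace preserving conditional expectations for $T \mapsto T_\pm$. They satisfy the Pimsner--Popa inequality $x \le C E_\pm(x)_\pm$ for $x \ge 0$. The map
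\[
P(T) = E_+(T_-) = E_-(T_+)
\]
encircles $T$ with a loop labelled by $S$. On $\End(H)$ it is unital, completely positive, and symmetric for the trace $T \mapsto \Tr(T_+)$. It exchanges the root and the leaves.

If $K$ is another representation, $x$ induces the morphism
\[
x^K = (1 \otimes \theta^K_S)(x \otimes 1)(1 \otimes \theta^K_S)^* \colon H \otimes K \otimes S \to H' \otimes K \otimes S.
\]
This operation preserves products and adjoints. We have $(T_\pm)^K = (T \otimes 1)_\pm$ and, by naturality, $E_\pm(x^K) = E_\pm(x) \otimes 1$. Moreover $x^K$ intertwines $(1 \otimes T)_-$ for every $T \in \End(K)$. We usually omit $K$ from the notation, so that operators act on the first tensor factor.

A \emph{vector over $H$} is a morphism $v \colon \un \to H \otimes K$, for some representation $K$, whose $H$-leg involves finitely many types. These types form its \emph{support}. We use the inner product $\Tr(x^* y)$ for morphisms with source $S$, and put $\norm{v} = \norm{v_+} = \norm{v_-}$. Then $\ip{v_\pm}{x v'_\pm} = \ip{v}{E_\pm(x) v'}$. Consequently
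\begin{equation}\label{eq:markov}
|\ip{v}{(P(T) - T) v}| \le 2 \norm{T}\, \norm{v}\, \norm{\nabla v} \qquad (T \in \End(H)).
\end{equation}
The projection $1_0$ onto the root component satisfies $P(1_0) = 1 - 1_0$. So an almost invariant vector has about half of its squared norm at the root.

Two types $W$ and $W'$ are \emph{neighbors} if $W'$ occurs in $S \otimes W \otimes S$. Neighbors have comparable dimensions, so the number of neighbors of a type is uniformly bounded. For a function $\varphi$ on types, let $\partial \varphi(W)$ be the maximum of $|\varphi(W') - \varphi(W)|$ over the neighbors of $W$.

\begin{lem}\label{lem:schur}
Let $x = \sum h(W', W) (1_{W'})_+ (1_W)_-$, where the sum is over pairs of neighbors, and put $h^\sharp(W) = \max_{W'} |h(W', W)|$. Then $x^* x \le C (h^\sharp)_-^2$, with $C$ depending only on $S$. The same holds with the signs exchanged. In particular $(\nabla \varphi)^2 \le C (\partial \varphi)_\pm^2$ for real $\varphi$.
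\end{lem}

\begin{proof}
Terms with distinct $W'$ have orthogonal ranges. For fixed $W'$, apply the Cauchy--Schwarz inequality to the boundedly many terms. For the last assertion note that $(1_{W'})_+ (1_W)_- = 0$ unless $W$ and $W'$ are neighbors.
\end{proof}

\begin{lem}\label{lem:mixing}
Suppose that $H$ has no nonzero finite subrepresentation. If $(v_k)$ is a bounded sequence of vectors over $H$ with $\norm{\nabla v_k} \to 0$, then $\norm{e v_k} \to 0$ for every finite projection $e$.
\end{lem}

\begin{proof}
Along an ultrafilter, $\ip{v_k}{T v_k}$ converges to $\Tr(\varrho_+ T_+)$ for all $T$ of finite rank, where $\varrho \ge 0$ has finite trace. For $x \in \End(H \otimes S)$ of finite rank, $\ip{v_k}{(E_+(x) - E_-(x)) v_k} \to 0$. Hence $\Tr(\varrho_+ x) = \Tr(\varrho_- x)$, and $\varrho$ is an intertwiner. Its spectral projections away from $0$ are finite subrepresentations, so $\varrho = 0$.
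\end{proof}

\subsection{Centralizers}

We say that $E$ \emph{centralizes} $H$ if $c_{H,E} c_{E,H} = 1$. A representation is \emph{symmetric} if it centralizes itself, that is, if the braid groups act on its tensor powers through the symmetric groups. For isometries $\xi \colon W \to E$ and $\eta \colon U \to H$ with $W, U \in \CC_{aa}$, put
\[
\mu(\xi, \eta) = \norm{(c_{E,H} - c_{H,E}^*)(\xi \otimes \eta)}.
\]

\begin{lem}\label{lem:centralizer}
\begin{enumerate}
\item We have $\mu(\xi \otimes \xi', \eta) \le \mu(\xi, \eta) + \mu(\xi', \eta)$. If $W$ is simple, then $\mu(\bar\xi, \eta) \le d(U) \mu(\xi, \eta)$.
\item The class of representations centralizing a given one is closed under direct sums, tensor products, conjugates, subrepresentations and ultraproducts.
\item The largest projection $e \in \End(E)$ with $(c_{H,E} c_{E,H} - 1)(e \otimes 1) = 0$ is a subrepresentation.
\item If $B$ is symmetric, its types in $\CC_{aa}$ generate a subcategory equivalent to $\Rep G$ for a compact group $G$.
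\end{enumerate}
\end{lem}

\begin{proof}
(1) The first inequality follows from the hexagon identities, because $c_{H,E'}^*$ is natural in $H$ and hence preserves the range of $\eta$. For the second, consider the compressions
\[
u = (\eta^* \otimes 1) \theta^H_W (1 \otimes \eta), \qquad u' = (\xi^* \otimes 1) \theta^E_U (1 \otimes \xi).
\]
For the normalized trace on $W \otimes U$, the morphism defining $\mu$ has squared $2$-norm $2 - 2 \re \tr(u' u)$. The compressions for $\bar\xi$ are rotations of $u^*$ and $u'^*$, so passing to $\bar\xi$ replaces $\tr(u'u)$ by its complex conjugate. Finally, every nonzero projection on $\bar W \otimes U$ has normalized trace at least $d(U)^{-2}$.

(2) This follows from (1) and the formula for the $2$-norm.

(3) The intertwiner $T = c_{H,E} c_{E,H} - 1$ satisfies $T_+ (e \otimes 1)_- = 0$. Applying $E_+$ gives $T (P(e) \otimes 1) = 0$. Thus $P(e) \le e$, which forces $e_- \le e_+$ and $e_+ \le e_-$.

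(4) By (2), all direct sums of tensor products of copies of $B$ and $\bar B$ centralize each other. Their braidings are therefore natural in both variables for all morphisms of ind-objects. They restrict to a unitary symmetry on the subcategory in question. The Doplicher--Roberts theorem~\cite{DR}, after the usual correction of the symmetry by signs, identifies this C$^*$-tensor category with $\Rep G$.
\end{proof}

\section{Harmonic Cocycles}

A \emph{cocycle} in $H$ is a natural family $D_U \colon U \to H \otimes U$, for $U \in \CC$, such that
\begin{equation}\label{eq:leibniz}
D_{U \otimes V} = D_U \otimes 1 + (\theta_U \otimes 1)(1 \otimes D_V).
\end{equation}
Naturality for the duality morphism $R \colon \un \to S \otimes S$ gives
\begin{equation}\label{eq:cup}
(\theta_S^* D_S \otimes 1) R = - (1 \otimes D_S) R.
\end{equation}
Hence $E_-(D_S) = -E_+(D_S)$. The cocycle is \emph{harmonic} if these vanish.

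Amenability will be used only through the following lemma.

\begin{lem}\label{lem:amenable}
Suppose that $\CC_{00}$ is amenable and has infinitely many simple objects.
\begin{enumerate}
\item There is a nonzero harmonic cocycle.
\item For $\epsilon > 0$ there is an object $U_\epsilon \in \CC$ with the following property. If $W \in \CC_{00}$ is a type of a representation $H$, there is a unit vector $v$ over $H$ with $\norm{\nabla v} < \epsilon$, supported on summands of $U_\epsilon \otimes W \otimes \bar U_\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
For $A \in \CC_{00}$ let $L(A) = \bigoplus_U U \otimes A \otimes \bar U$, where $U$ runs through the simple objects of $\CC \otimes \un_0$. Give it the regular half-braiding of~\cite[Section 3.2]{NY}, which acts on the two outer factors. Put $L = L(\un_0)$. Then $\Hom(\un, L)$ is the $\ell^2$-space of the objects $U$. On it, $P$ is multiplication by $S$ followed by division by $w_a$, and $\norm{\nabla f}^2 = 2 \ip{f}{f - Pf}$.

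Amenability gives finitely supported vectors $f_0$ on which each $Y_i \otimes \bar Y_i$ acts almost as $d(Y_i)^2$. Then $f = f_0 + \sum_i d(Y_i)^{-1} \bar Y_i f_0$ is almost fixed by $P$. A fixed vector would be proportional to the function $d$ by the Perron--Frobenius argument, and $d$ is not square summable.

(1) By the above there are $\lambda_k \to 0$, $\lambda_k > 0$, and unit vectors $f_k$ in the spectral subspace of $1 - P$ for $[\lambda_k, 2\lambda_k]$. The cocycles
\[
D^k_U = \lambda_k^{-1/2} \bigl(\theta_U (1 \otimes f_k) - f_k \otimes 1\bigr)
\]
satisfy $2 \le \Tr(D_S^{k*} D^k_S) \le 4$ and $E_+(D^k_S) \to 0$. For fixed $U$ they are bounded by \eqref{eq:leibniz}, and involve only types in $U \otimes \bar U$. Their limit in an ultrapower of $L$ is the required cocycle.

(2) Choose an isometry $\xi \colon \un_0 \to H \otimes \bar W$. Then $\bigoplus_U (\theta_U \otimes 1 \otimes 1)(1 \otimes \xi \otimes 1)$ is an isometric intertwiner $L \to H \otimes L(\bar W)$. Apply it to an almost fixed unit vector of finite support.
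\end{proof}

Let $D$ be a nonzero harmonic cocycle with operator norm $\norm{D_S} \le 1$. Put $\beta = E_+(D_S D_S^*)$ and let $p$ be its support. This projection is finite, and \eqref{eq:cup} gives
\begin{equation}\label{eq:support}
p_+ D_S = p_- D_S = D_S.
\end{equation}
We may and do assume that $H$ is generated by $p$, so that the supports of $\sum_{l \le k} P^l(\beta)$ increase to $1$.

At a leaf $i$ the object $\un_i \otimes S = \bar Y_i$ is simple. Harmonicity there says that $D_{\bar Y_i}$ has no component of unit type. Therefore
\begin{equation}\label{eq:leaf}
\text{$p$ is nonzero at some leaf, and at the leaves it has only short types.}
\end{equation}

For a type $W$, the morphism $D_W$ is a multiple of an isometry. We put
\[
r(W) = \norm{D_W}, \qquad [T](W) = \norm{(T \otimes 1) D_W} \quad (T \in \End(H)).
\]
By \eqref{eq:leibniz} we have $\partial r \le 2$, and $r \le 2$ on the types of $p$.

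We now evaluate the cocycle on $H$ itself:
\[
\D = \bigoplus_W D_W \otimes 1_{H_W} \colon H \to H \otimes H.
\]
This operator may be unbounded, but it is bounded on any finite set of types. It satisfies $\D 1_W = (1 \otimes 1_W) \D$ and $(T\D)^* T\D = [T]^2$, where $T$ acts on the first factor. Write $c = c_{H,H}$. Naturality of $D$ with respect to $\theta_S \colon S \otimes H \to H \otimes S$, combined with \eqref{eq:leibniz}, gives
\begin{equation}\label{eq:Z}
Z := \nabla \D = Z_1 - Z_2, \quad Z_1 = (D_S)^H = (c^* \otimes 1)(1 \otimes D_S), \quad Z_2 = (c \otimes 1)(1 \otimes D_S).
\end{equation}
The second formula for $Z_1$ is naturality of $\theta$ with respect to $D_S$. Thus $\norm{Z} \le 2$, and harmonicity gives $E_\pm(Z_1) = 0 = E_+(Z_2)$. We put
\[
\omega = E_+(Z^* Z) \in \End(H).
\]

\begin{lem}\label{lem:omega}
\begin{enumerate}
\item Let $\xi_k \colon W_k \to H$ be isometries from types such that $\xi_k^* P^l(\omega) \xi_k \to 0$ for every $l$. Then $\mu(\xi_k, \eta) \to 0$ for every $\eta$. In particular $H$ is symmetric if $\omega = 0$.
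\item If $r$ is bounded on the types of $H$, then $P(r^2) = r^2 + \omega$. In particular $H$ is symmetric if it is finite.
\item For every vector $v$ over $H$ we have $\ip{v}{\omega v} \le 4 \norm{\nabla v} \bigl(\norm{[p] v} + \norm{v}\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\Omega = |c - c^*|^2$, and put $\omega_\gamma = (\mathrm{id} \otimes \Tr)(\Omega (1 \otimes \gamma))$ for $\gamma$ of finite rank. Then $\omega = \omega_\beta$. Since $\Omega_+ = \Omega_-$, we may evaluate $\Tr(\Omega_\pm (\gamma' \otimes 1)_- (1 \otimes \gamma)_+)$ using either $E_+$ or $E_-$. Comparing the results for all $\gamma'$ gives $P(\omega_\gamma) = \omega_{P(\gamma)}$. The assertion follows when $\eta$ has range in the support of some $\sum_{l \le n} P^l(\beta)$, and then for all $\eta$ by approximation.

(2) We have $P(r^2) = E_+((\D_+ - Z)^* (\D_+ - Z))$ and $E_+(Z) = 0$. If $H$ is finite, taking traces gives $\omega = 0$.

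(3) Let $u = \D v$. As $E_\pm(Z_1) = 0$, both $\ip{Z_1 v_+}{u_+}$ and $\ip{Z_1 v_-}{u_-}$ vanish. Subtracting them and using $\nabla u = \D_- \nabla v + Z v_+$, we obtain
\[
\ip{Z_1 v_-}{Z v_+} = - \ip{Z_1 \nabla v}{u_+} - \ip{\D_-^* Z_1 v_-}{\nabla v}.
\]
By \eqref{eq:support}, the first term on the right has modulus at most $\norm{\nabla v} \norm{pu} = \norm{\nabla v} \norm{[p] v}$. The operator $\D_-^* Z_1 = (p \D)_-^* Z_1$ commutes with each $(1_W)_-$ and has norm at most $[p](W)$ on its range. So the second term has the same bound. Replacing $v_-$ by $v_+$ on the left costs at most $2 \norm{\nabla v} \norm{v}$. Finally $Z_1^* Z_1 = Z_2^* Z_2$, so that $2 \re \ip{Z_1 v_+}{Z v_+} = \norm{Z v_+}^2 = \ip{v}{\omega v}$.
\end{proof}

\section{Existence of Symmetric Representations}\label{sec:main}

\begin{thm}\label{thm:main}
If $\CC_{00}$ is amenable and has infinitely many simple objects, then some symmetric representation of $\CC$ has a short type.
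\end{thm}

The proof occupies this section. We assume that no symmetric representation has a short type, and derive a contradiction.

Take a nonzero harmonic cocycle as above. Its component in any finite subrepresentation vanishes, by Lemma~\ref{lem:omega}(2) and \eqref{eq:leaf}. Since $p$ generates $H$, it follows that \emph{$H$ has no nonzero finite subrepresentation}. From now on $C$ denotes constants which may depend on these fixed data, but not on the vectors or scales considered.

The plan is the following. Lemmas~\ref{lem:mixing} and~\ref{lem:omega}(3) will rule out unit vectors which are supported on $0 < r \le \rho$ and are invariant up to $O(1/\rho)$. Amenability provides almost invariant vectors, but with no control on their support. Since $\nabla \D$ is bounded, we can apply $\D$ to such a vector and keep the part of the new first leg which has smaller $r$. Repeating this brings the support under control. The difficulty is that $H$ may have subobjects on which $\omega$ is small, and the descent has to avoid them. We study these first.

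\subsection{Types with small monodromy}

\begin{lem}\label{lem:sigma}
There is a set $\Sigma$ of types, containing the units, with the following properties. Here $\Pi \in \End(H)$ is its characteristic function.
\begin{enumerate}
\item For $W, W' \in \Sigma$, neither $\bar W \otimes W'$ nor $W' \otimes \bar W$ contains a short type.
\item For some $k$ we have $1 - \Pi \le k \sum_{l \le k} P^l(\omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma_k$ consist of the units and of the types on whose isotypic component the inequality $\sum_{l \le k} P^l(\omega) \ge 1/k$ fails. It satisfies (2). Suppose that (1) fails for all $k$. Along a subsequence, a fixed short type $V$ then occurs in, say, $\bar W_k \otimes W'_k$ with $W_k, W'_k \in \Sigma_k$.

Put $H' = H \oplus \un$. By Lemma~\ref{lem:omega}(1) there are isometries $\xi_k \colon W_k \to H'$ and $\xi'_k \colon W'_k \to H'$ such that $\mu(\xi_k, \eta)$ and $\mu(\xi'_k, \eta)$ tend to $0$ for every $\eta$ with values in $H$. By Lemma~\ref{lem:centralizer}(1), the same holds for the restrictions of $\bar\xi_k \otimes \xi'_k$ to $V$. These define an isometry $\zeta$ from $V$ into an ultrapower $E$ of $\bar H' \otimes H'$, with $\mu(\zeta, \eta) = 0$ for all $\eta$.

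By Lemma~\ref{lem:centralizer}(3), the range of $\zeta$ lies in a subrepresentation $B \subset E$ which centralizes $H$. By Lemma~\ref{lem:centralizer}(2), $B$ centralizes $E$, and hence itself. Thus $B$ is symmetric and has the short type $V$, contrary to our assumption.
\end{proof}

By Frobenius reciprocity, (1) says that for a simple summand $Y$ of $S$, the functors $- \otimes Y$ and $Y \otimes -$ are fully faithful on those objects with types in $\Sigma$ with which $Y$ can be composed. It also shows that $\Sigma$ contains no short type. Hence $\Pi p = 0$ at the leaves, by \eqref{eq:leaf}. Define
\[
\Delta = 1 - \Pi + \Pi P(1 - \Pi), \qquad \lambda_0 = \min_i d(Y_i) / w_0.
\]
Thus $\Delta$ is a positive contraction, which measures the probability of leaving $\Sigma$ in one step. The Pimsner--Popa inequality gives
\begin{equation}\label{eq:leak}
1 - \Pi_\mp \le C \Delta_\pm.
\end{equation}

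\begin{lem}\label{lem:rigid}
Let $W$ be a type at the root on whose isotypic component $\Delta \ge \lambda_0$ fails. Then $r(W) = 0$, and $r(W') = 0$ for every $W' \in \Sigma$ with $\Hom(W \otimes S, S \otimes W') \ne 0$.
\end{lem}

\begin{proof}
Clearly $W \in \Sigma$. For each $i$ there is $W_i \in \Sigma$ with $\Hom(W \otimes Y_i, Y_i \otimes W_i) \ne 0$, as otherwise $\Delta \ge d(Y_i)/w_0$ on this component. By full faithfulness $W_i$ is unique, and we have isomorphisms of simple objects $W \otimes Y_i \cong Y_i \otimes W_i$ and $W_i \otimes \bar Y_i \cong \bar Y_i \otimes W$. In particular $d(W_i) = d(W)$. With $V = W \oplus \bigoplus_i W_i$ we obtain a unitary $u \colon V \otimes S \to S \otimes V$.

Naturality of $D$ with respect to $u$ reads $A + B = A' + B'$, where
\begin{align*}
A &= (1 \otimes u)(D_V \otimes 1) u^*, & B &= (1 \otimes u)(\theta_V \otimes 1)(1 \otimes D_S) u^*,\\
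A' &= (\theta_S \otimes 1)(1 \otimes D_V), & B' &= D_S \otimes 1.
\end{align*}
Taking the partial trace over $S$ first shows that $\Tr(A^* B) = \Tr(A'^* B') = 0$, by harmonicity.

The $H$-leg of $A$ has types in $V \otimes \bar V$, and that of $B'$ has only short and unit types. By Lemma~\ref{lem:sigma}(1), only unit types contribute to $\Tr(A^* B')$. The unit component of $D_V$ has the form $\zeta \otimes 1$ for some $\zeta \colon \un \to H$, and hence so does that of $A$. Therefore
\[
\Tr(A^* B') = d(W) \Tr((\zeta^* \otimes 1) D_S) = 0.
\]
After composition with $\theta_{S \otimes V}^*$, the morphisms $A'$ and $B$ become $1 \otimes \theta_V^* D_V$ and $(u \otimes 1)(1 \otimes \theta_S^* D_S) u^*$. The mirror image of the last argument gives $\Tr(A'^* B) = 0$.

It follows that $\Tr(|A - A'|^2) = \Tr((A - A')^* (B' - B)) = 0$. Let $e$ be the smallest projection in $\End(H)$ with $(e \otimes 1) D_V = D_V$. It is finite, and $A = A'$ gives $e_- \le e_+$. These two projections have equal traces, so $e$ is a subrepresentation. Hence $e = 0$ and $D_V = 0$.
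\end{proof}

\begin{lem}\label{lem:start}
For every $\epsilon > 0$ there is a unit vector $v$ over $H$, supported on $\{r > 0\}$, with $\norm{\nabla v} < \epsilon$.
\end{lem}

\begin{proof}
On the summands of $U_\epsilon \otimes W \otimes \bar U_\epsilon$, the function $r$ differs from $r(W)$ by an amount bounded independently of $W$. By Lemma~\ref{lem:amenable}(2) it suffices to show that $r$ is unbounded on the types of $H$. (It is then unbounded at the root, as $\partial r \le 2$.)

Suppose that it is bounded. By Lemma~\ref{lem:omega}(2) the partial sums of $\sum_l P^l(\omega)$ are bounded. By Lemma~\ref{lem:sigma}(2), so are those of $\sum_l P^l(\Delta)$. Lemma~\ref{lem:rigid} gives $1_0 r^2 \le C \Delta$, while $P^{2l}(1_0 r^2) \ge 1_0 r^2$ for all $l$. Hence $1_0 r^2 = 0$. At the leaves we then have $r^2 + \omega = P(1_0 r^2) = 0$. Thus $r = 0$ on $H$, so $\omega = 0$ and $\Pi = 1$. This contradicts \eqref{eq:leaf}.
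\end{proof}

We next introduce weights which damp the part of $H$ where $\Delta$ is small. Let $\rho_j = 4^j$, where $j$ is always sufficiently large. Put
\[
\varphi_j(\lambda) = (1 + \rho_j \sqrt\lambda)^{-2} \quad (\lambda < \lambda_0), \qquad \varphi_j(\lambda) = 0 \quad (\lambda \ge \lambda_0),
\]
and define
\[
q_j = 1_0 \varphi_j(\Delta), \qquad Q_j = q_j + \Pi P(q_j), \qquad g_j = 1 - Q_j.
\]
We have $0 \le Q_j \le \Pi$, and $Q_j$ is supported on $\{r = 0\}$ by Lemma~\ref{lem:rigid}. Let $\chi_j$ be the function of $r$ which equals $1$ for $r \le \rho_j$, vanishes for $r \ge 2\rho_j$, and is affine in between. Finally put
\[
G_j = \chi_j g_j = \chi_j - Q_j, \qquad F_j = \chi_j - \chi_{j-1}, \qquad \Lambda = 1_{\{r \le 2\}} \Delta^{1/2}.
\]

\begin{lem}\label{lem:weights}
Omitting the index $j$ where there is no ambiguity, we have:
\begin{enumerate}
\item $(\nabla Q)^2 \le C \rho^{-2} G_\pm^2$;
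\item $g_{j-1}^2 \le 4 g_j^2$ and $g_j^2 \le 25 g_{j-1}^2$;
\item $Q p Q \le C \rho^{-2} G^2$ and $\Lambda^2 \le 2 G \Delta G + C \rho^{-2} G^2$;
\item $\pm \nabla Q \le C \rho^{-1} (t G^2 + t^{-1} \Lambda^2)_-$ for every $t > 0$;
\item $Q - P(Q) \ge \rho^{-2} \bigl(\frac12 1_0 1_{\{\Delta < \lambda_0\}} G^2 - C \Lambda^2\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
Work on $H \otimes Y$ for a simple summand $Y$ of $S$. One of the signs $\pm$ refers to the root and the other to a leaf. Denote them by $\circ$ and $\bullet$ respectively. Put $\pi = 1 - \Pi_\bullet$, and write $q$ for $q_\circ$.

By full faithfulness, $\Pi_\bullet q \Pi_\bullet$ has the form $T_\bullet$. Only one generator meets the leaf, so applying $E_\bullet$ shows that $T$ is the component of $Q$ at that leaf. Thus
\begin{equation}\label{eq:gradQ}
Q_\circ - Q_\bullet = \pi q + q \pi - \pi q \pi.
\end{equation}
The function $\varphi$ satisfies
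\[
\sqrt\lambda\, \varphi \le \rho^{-1} (1 - \varphi), \qquad \sqrt\lambda \le 2 (1 - \varphi), \qquad \lambda \varphi \le \rho^{-2}.
\]
Together with $\pi \le C \Delta_\circ$, these give for every morphism $x$ into $H \otimes Y$
\begin{equation}\label{eq:pi}
\norm{\pi q x} \le C \rho^{-1} \norm{g_\circ x}, \qquad \norm{\pi x} \le C \norm{g_\circ x}, \qquad \pi q \pi \le C \rho^{-2} \pi.
\end{equation}
In particular $\norm{q \pi} \le C/\rho$. It follows that $\norm{(\nabla Q) x} \le C \rho^{-1} \norm{g_\circ x}$, and therefore
\begin{equation}\label{eq:compare}
\norm{g_\bullet x} = (1 + O(\rho^{-1})) \norm{g_\circ x}.
\end{equation}
Since $Q$ is supported on $\{r = 0\}$ and $\partial r \le 2$, both $Q_+$ and $Q_-$ are supported under $(1_{\{r \le 2\}})_\pm$ for either sign. We may thus insert this projection in all our estimates, and on its range $g$ agrees with $G$. This proves (1).

At the root, (2) follows from $1 - \varphi_{j-1} \le 1 - \varphi_j \le 4 (1 - \varphi_{j-1})$. It is transferred to the leaves by \eqref{eq:compare}.

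For (3), note that $D_Y^* Q_\bullet = 0$ by \eqref{eq:support}, since $\Pi p = 0$ at the leaves. So $D_Y^* Q_+$ equals either $0$ or $D_Y^* \nabla Q$. Applying $E_+$ and (1) gives $Q \beta Q \le C \rho^{-2} G^2$, and we have $p \le C \beta$. Similarly $(1 - \Pi_-) Q_+ = (1 - \Pi_-) \nabla Q$ gives $Q \Delta Q \le C \rho^{-2} G^2$. The bound on $\Lambda^2$ follows because $G + Q = 1$ on $\{r \le 2\}$.

By \eqref{eq:gradQ} and \eqref{eq:pi} we have $|\ip{x}{(\nabla Q) x}| \le C \rho^{-1} \norm{\pi x} \norm{g_\circ x}$. As $\pi \le C \Delta_\pm$ for both signs, (4) follows from \eqref{eq:compare}.

Finally, apply $E_\circ$ and $E_\bullet$ to \eqref{eq:gradQ}, summed over all $Y$. We find that $Q - P(Q)$ equals $2 \Delta \varphi(\Delta) - E_\circ(\pi q \pi)$ at the root, and $- E_\bullet(\pi q \pi)$ at the leaves. The subtracted terms are at most $C \rho^{-2} \Lambda^2$ by \eqref{eq:pi}. For $\lambda < \lambda_0$ we have $4 \rho^2 \lambda \varphi \ge (1 - \varphi)^2$, which gives (5).
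\end{proof}

\subsection{Descent of almost invariant vectors}

Define functions and sets of types by
\[
n_j = \rho_j + [G_j], \qquad \RR_j = \{ W \mid n_{j+1}(W) \le 12\, n_j(W) \}.
\]
Thus $n_j(W)$ measures the part of $D_W$ lying at scales up to $\rho_j$, and $\RR_j$ is defined by a doubling condition. Since $\rho_j \le n_j \le \rho_j + r$, we have
\begin{equation}\label{eq:small}
\{ r \le 2 \rho_{j+1} \} \subset \RR_j.
\end{equation}
Lemma~\ref{lem:weights}(2) and the identity $G_j = \chi_{j-1} g_j + F_j$ give
\begin{equation}\label{eq:shell}
n_{j-1} \le 2 n_j, \qquad n_j \le 5 n_{j-1} + [F_j].
\end{equation}

\begin{lem}\label{lem:descent}
Let $v$ be a vector over $H$, supported on $\RR_j$, with $\norm{v} \le 1$.
\begin{enumerate}
\item We have $\partial n_j \le C n_j / \rho_j$ on $\RR_j$.
\item The vector $w = G_j \D n_j^{-1} v$ satisfies $\norm{w} \le 1$ and $\norm{\nabla w} \le \norm{\nabla v} + C / \rho_j$.
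\item If $v$ is also supported on $\{r > 0\}$, there is a vector $v'$ over $H$, supported on $\RR_{j-1} \cap \{r > 0\}$, with $\norm{v'} = \norm{v}$ and $\norm{\nabla v'} \le \norm{\nabla v} + C / \rho_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T$ be $G_j$ or $F_j$. The functions $\partial \chi_j$ and $\partial \chi_{j-1}$ are at most $8/\rho_j$, and vanish unless $0 < r \le \rho_{j+1}$, where $G_{j+1} = 1$. So Lemmas~\ref{lem:schur} and~\ref{lem:weights} give $(\nabla T)^2 \le C \rho_j^{-2} (G_{j+1})_-^2$. Since $\nabla(T \D) = T_+ Z + (\nabla T) \D_-$, we get
\begin{equation}\label{eq:gradTD}
|\nabla(T \D)|^2 \le C \rho_j^{-2} (n_{j+1})_-^2.
\end{equation}
In the same way, \eqref{eq:leibniz} shows that $(T \otimes 1) D_{S \otimes W \otimes S}$ is within $C n_{j+1}(W) / \rho_j$ of $(\theta_S \otimes 1)(1 \otimes (T \otimes 1) D_W \otimes 1)$ in operator norm. The latter is $[T](W)$ times an isometry. Restricting to a simple summand, we obtain
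\begin{equation}\label{eq:lip}
\partial [T] \le C n_{j+1} / \rho_j.
\end{equation}
This proves (1).

Suppose now that $\nu$ and $\sigma$ are functions with $\nu \ge \max([T], n_j/6)$ and $|\sigma| \le 1$, such that $\partial \nu \le C n_j / \rho_j$ and $\partial \sigma \le C / \rho_j$ on $\RR_j$. We claim that
\begin{equation}\label{eq:cost}
\norm{\nabla(T \D \sigma \nu^{-1})\, v_-} \le C / \rho_j.
\end{equation}
Indeed, this gradient is $\nabla(T\D) (\sigma/\nu)_- + (T\D)_+ \nabla(\sigma/\nu)$. The first term is handled by \eqref{eq:gradTD}. In the second we may replace $(T \D)_+$ by $\nu_+$. Then Lemma~\ref{lem:schur} applies, because for $W \in \RR_j$ and a neighbor $W'$,
\[
\nu(W') \left| \frac{\sigma(W')}{\nu(W')} - \frac{\sigma(W)}{\nu(W)} \right| \le \partial \sigma(W) + \frac{\partial \nu(W)}{\nu(W)} \le \frac{C}{\rho_j}.
\]
For any contraction $U$ we have $\norm{\nabla(U v)} \le \norm{\nabla v} + \norm{(\nabla U) v_-}$. Thus (2) follows by taking $T = G_j$, $\nu = n_j$ and $\sigma = 1$.

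For (3) put $t = n_{j-1} / n_j$. By \eqref{eq:shell} and \eqref{eq:lip} we have $t \le 2$, and $\partial t \le C / \rho_j$ on $\RR_j$. Let $\alpha$ be the function of $t$ which equals $\pi/2$ for $t \le 1/12$, vanishes for $t \ge 1/6$, and is affine in between. Let $\nu = \max([F_j], n_j/6)$. By \eqref{eq:shell}, $\nu = [F_j]$ wherever $\alpha \ne 0$. Hence
\[
U = \cos\alpha \oplus F_j \D \frac{\sin\alpha}{\nu} \colon H \to H \oplus (H \otimes H) = H \otimes (\un \oplus H)
\]
is an isometry. Put $v' = U v$. The bound on $\norm{\nabla v'}$ follows from \eqref{eq:cost} and Lemma~\ref{lem:schur}. The first summand of $v'$ is supported where $r > 0$ and $t > 1/12$. The second is supported where $\rho_{j-1} \le r \le 2 \rho_j$. Both sets lie in $\RR_{j-1} \cap \{r > 0\}$, the latter by \eqref{eq:small}.
\end{proof}

\begin{lem}\label{lem:controlled}
Fix $A > 0$. For each large $j$, let $v_j$ be a vector over $H$ of norm at most $1$, supported on $\RR_j \cap \{n_j \le A \rho_j\}$, such that $\norm{\nabla v_j} = O(\rho_j^{-1})$. Then $\ip{v_j}{\Delta v_j} \to 0$.
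\end{lem}

\begin{proof}
Let $w_j = G_j \D n_j^{-1} v_j$. Lemmas~\ref{lem:descent}(2) and~\ref{lem:mixing} give $\norm{p w_j} \to 0$. We have $p = p G_j + p Q_j$, so $[p] \le [p G_j] + C n_j / \rho_j$ by Lemma~\ref{lem:weights}(3). Consequently
\[
\norm{[p] v_j} \le A \rho_j \norm{p w_j} + C A = o(\rho_j).
\]
Lemma~\ref{lem:omega}(3) now gives $\ip{v_j}{\omega v_j} \to 0$. By \eqref{eq:markov} the same holds with any $P^l(\omega)$ in place of $\omega$. By Lemma~\ref{lem:sigma}(2), a finite linear combination of these operators dominates $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $j$, take a vector as in Lemma~\ref{lem:start} with $\epsilon = \rho_j^{-1}$. By \eqref{eq:small} it is supported on $\RR_k$ for some $k > j$. Apply Lemma~\ref{lem:descent}(3) successively at the scales $k, k-1, \ldots, j+1$. The errors form a geometric series, so that, however large $k$ is, we obtain a unit vector $v = v_j$ supported on $\RR_j \cap \{r > 0\}$ with
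\[
\norm{\nabla v} \le C / \rho_j.
\]
We omit the index $j$ and let it tend to infinity.

\emph{Step 1.} Let $y = \rho / n$, a function with values in $(0, 1]$. We show that
\begin{equation}\label{eq:y}
\norm{y v} \to 0.
\end{equation}
By Lemma~\ref{lem:descent}(1), $\partial y \le C/\rho$ on $\RR_j$. So for fixed $A$, Lemma~\ref{lem:controlled} applies to $v' = \max(y - A^{-1}, 0) v$, and $\ip{v'}{\Delta v'} \to 0$. As $v'$ is supported on $\{r > 0\}$, Lemma~\ref{lem:rigid} gives $\norm{1_0 v'} \to 0$. Then $\norm{v'} \to 0$ by \eqref{eq:markov}. Since $A$ is arbitrary, \eqref{eq:y} follows.

\emph{Step 2.} Put $u = \D n^{-1} v$ and $w = G u$. By \eqref{eq:y} we have $\norm{w} = \norm{(1 - y) v} \to 1$. The vector $w$ is supported on $\{r \le 2\rho\}$, which is contained in $\RR_j \cap \{n \le 3\rho\}$. Moreover $\norm{\nabla w} = O(\rho^{-1})$ by Lemma~\ref{lem:descent}(2). A second application of Lemma~\ref{lem:controlled} gives $\ip{w}{\Delta w} \to 0$. By Lemma~\ref{lem:weights}(3),
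\begin{equation}\label{eq:Lambda}
\norm{\Lambda u} \to 0.
\end{equation}
Also $\norm{1_0 w}^2 \to 1/2$ by \eqref{eq:markov}. Lemma~\ref{lem:weights}(5) therefore gives
\begin{equation}\label{eq:lower}
\ip{u}{(Q - P(Q)) u} \ge \bigl(\tfrac14 - o(1)\bigr) \rho^{-2}.
\end{equation}

\emph{Step 3.} We show that the left hand side of \eqref{eq:lower} is $o(\rho^{-2})$. It equals both $\ip{u_+}{(\nabla Q) u_+}$ and $-\ip{u_-}{(\nabla Q) u_-}$. Hence
\begin{equation}\label{eq:parts}
2 \ip{u}{(Q - P(Q)) u} = 2 \re \ip{u_-}{(\nabla Q) \nabla u} + \ip{\nabla u}{(\nabla Q) \nabla u}.
\end{equation}
Write
\[
\nabla u = (\D n^{-1})_- z + Z (n^{-1} v)_+, \qquad z = \nabla v + (n_- n_+^{-1} - 1) v_+.
\]
Lemmas~\ref{lem:schur} and~\ref{lem:descent}(1) give $\norm{z} = O(\rho^{-1})$, and \eqref{eq:y} gives $\norm{n^{-1} v} = o(\rho^{-1})$. In particular $\norm{G_- \nabla u} = O(\rho^{-1})$.

By Lemma~\ref{lem:weights}(3) and (4) we have $\pm \nabla Q \le C \rho^{-1} G_-^2$. So the last term of \eqref{eq:parts} is $O(\rho^{-3})$, and the contribution of $Z (n^{-1} v)_+$ to the other term is $o(\rho^{-2})$. What remains is $2 \re \ip{v_-}{B z}$, where
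\[
B = (\D n^{-1})_-^* (\nabla Q) (\D n^{-1})_-.
\]
Here $\nabla Q$ acts on the new first leg, so the self-adjoint operator $B$ commutes with every $(1_W)_-$. Put $f = [\Lambda] / n$. On the range of $(1_W)_-$, Lemma~\ref{lem:weights}(4) bounds the norm of $B$ by
\[
C \rho^{-1} \inf_{t > 0} \bigl(t + t^{-1} f(W)^2\bigr) = 2 C \rho^{-1} f(W).
\]
Therefore
\[
|\ip{v_-}{B z}| \le C \rho^{-1} \norm{f v}\, \norm{z} = C \rho^{-1} \norm{\Lambda u}\, \norm{z},
\]
which is $o(\rho^{-2})$ by \eqref{eq:Lambda}. This contradicts \eqref{eq:lower} and proves the theorem.
\end{proof}

\section{Structure of Amenable Subfactors}

We first state the consequence for tensor categories. Representations of a category with simple unit are defined as in Section~\ref{sec:prelim}.

\begin{thm}\label{thm:cat}
Let $\DD$ be a finitely generated amenable rigid C$^*$-tensor category with simple unit, which is not a fusion category. Then $\DD$ has a symmetric representation which is not a multiple of the trivial one. Moreover, $\DD$ is either faithfully graded by a nontrivial group, or has a full subcategory $\Rep G$ for a nontrivial compact group $G$.
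\end{thm}

\begin{proof}
If $\DD$ is faithfully graded by a nontrivial group $\Gamma$, the regular representation of $\Gamma$ defines a nontrivial symmetric half-braiding on $\un \otimes \ell^2 \Gamma$.

Otherwise the universal grading of $\DD$ is trivial. Then $\DD$ is generated by the objects $Y \otimes \bar Y$ with $Y$ simple~\cite[Section 3.6]{EGNO}. By finite generation, finitely many objects $Y_1, \ldots, Y_m$ suffice. In the category of $(m+1) \times (m+1)$ matrices over $\DD$, place $Y_i$ in the entry $(0, i)$, and let $\CC$ be the subcategory which they generate. Then $\CC_{00} = \DD$, and Theorem~\ref{thm:main} gives a symmetric representation $B$ with a short type. Each $\CC_{aa}$ is a full subcategory of $\DD$, so Lemma~\ref{lem:centralizer}(4) provides the group $G$.

It remains to see that the root component of $B$ is a nontrivial representation of $\DD$. If $\zeta \colon \un_0 \to B$ is invariant under $Y_i \otimes \bar Y_i$, then the normalized partial trace of $\theta_{Y_i}^* (\zeta \otimes 1)$ has the same norm as $\zeta$. This forces $\theta_{Y_i}^* (\zeta \otimes 1) = 1 \otimes \zeta'$ for some $\zeta' \colon \un_i \to B$. So if the root component were a multiple of the trivial representation, $B$ would have only unit types.
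\end{proof}

Call an irreducible subfactor $N \subset M$ of finite index \emph{of group type} if the $N$-bimodule $L^2(M)$ generates a category equivalent to $\Rep G$ for a compact, possibly finite, group $G$. The Q-system $L^2(M)$ is then a finite dimensional C$^*$-algebra $A$ with an ergodic action of $G$. The index is the integer $\dim A$, and the standard invariant is that of Wassermann's inclusion $R^G \subset (R \otimes A)^G$ for a minimal action of $G$. We say that $N \subset M$ is \emph{of dual group type} if its basic construction $M \subset M_1$ is of group type. For finite groups, the inclusions $R^H \subset R$ and $R \subset R \rtimes K$ are of group type and of dual group type respectively.

\begin{thm}\label{thm:subf}
Let $N \subset M$ be an irreducible inclusion of II$_1$ factors, of finite index and with amenable principal graph. Then there are intermediate subfactors
\[
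N = P_0 \subset P_1 \subset \cdots \subset P_k \subset Q_l \subset \cdots \subset Q_1 \subset Q_0 = M
\]
such that each $P_i \subset P_{i+1}$ is of group type, each $Q_{i+1} \subset Q_i$ is of dual group type, and $P_k \subset Q_l$ has finite depth. The case $P_k = Q_l$ is allowed.
\end{thm}

\begin{proof}
There is nothing to prove if $N \subset M$ has finite depth. Otherwise apply Theorem~\ref{thm:main} with $m = 1$, and then Lemma~\ref{lem:centralizer}(4). There are two cases.

In the first case there is a full subcategory $\Rep G$ of $N$-bimodules containing a nontrivial summand of $L^2(M)$. The sum $P$ of the $N$-subbimodules of $M$ which belong to this subcategory is closed under products and adjoints. So $P$ is an intermediate subfactor different from $N$, and $N \subset P$ is of group type.

In the second case the same holds for $M \subset M_1$. By duality of intermediate subfactors, we get $N \subset Q \subsetneq M$ with $Q \subset M$ of dual group type.

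The remaining inclusion, $P \subset M$ or $N \subset Q$, is irreducible and has index at most $[M:N]/2$. It is amenable, since its $M$-bimodules, respectively its $N$-bimodules, form a subcategory of those of $N \subset M$. We repeat the argument with this inclusion. The process stops after at most $\log_2 [M:N]$ steps.
\end{proof}

When $M$ is hyperfinite, Popa's classification~\cite{Po1,Po2} identifies the steps of group type with the inclusions $R^G \subset (R \otimes A)^G$ themselves. In the special case without intermediate subfactors, the chain has a single step.

\begin{rmk}
The theorem applies to subfactors defined by shifts, as in~\cite{Y}. Let $\sigma$ be an endomorphism of $M$ such that the algebras $A_n = \sigma^n(M)' \cap M$ generate $M$. Suppose that $N = \sigma(M)$ is irreducible of finite index, and let $\Gamma_n$ be the inclusion matrix of $\sigma(A_{n-1}) \subset A_n$. The entropy estimates of Pimsner--Popa~\cite{PP1,PP2} give
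\[
\log [M:N] = H(M \mid N) \le \liminf_n H(A_n \mid \sigma(A_{n-1})) \le \sup_n \log \norm{\Gamma_n}^2.
\]
Each $\Gamma_n$ is a corner of the fusion matrix of $\sigma$, so the principal graph is amenable. This covers the shift of the generators for any extremal character of the infinite symmetric group or braid group, whenever the resulting subfactor is irreducible of finite index.
\end{rmk}

\subsection{Index and depth}

Let us call a number $x$ \emph{indivisible} if there is no prime number $\ell$ for which $x / \ell$ is an algebraic integer. Algebraic units such as $4 \cos^2(\pi/5)$ are indivisible. So are all products of powers of this number and of the Haagerup index $(5 + \sqrt{13})/2$.

\begin{cor}\label{cor:index}
The index of an irreducible amenable subfactor of infinite depth has the form $n x$, where $n \ge 2$ is an integer and $x$ is the index of an irreducible subfactor of finite depth. In particular it is a cyclotomic integer, and every irreducible amenable subfactor of indivisible index has finite depth.
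\end{cor}

\begin{proof}
Take $x = [Q_l : P_k]$ in Theorem~\ref{thm:subf}. It is a cyclotomic integer by~\cite{ENO}.
\end{proof}

The last statement uses Theorem~\ref{thm:main} for general $m$.

\begin{cor}\label{cor:position}
Let $N \subset M^{(1)}, \ldots, N \subset M^{(m)}$ be irreducible inclusions of II$_1$ factors with finite indivisible indices. Then the category of $N$-bimodules generated by $L^2(M^{(1)}), \ldots, L^2(M^{(m)})$ is either a fusion category or nonamenable.
\end{cor}

\begin{proof}
Let $Y_i$ be the $N$-$M^{(i)}$-bimodule $L^2(M^{(i)})$, so that the category in question is $\CC_{00}$. Suppose that it is amenable and infinite. By Theorem~\ref{thm:main} and the proof of Theorem~\ref{thm:subf}, some $N \subset M^{(i)}$ is the composition of two amenable inclusions, one of which has integer index at least $2$. The index of the other is an algebraic integer, by Theorem~\ref{thm:subf}. This contradicts indivisibility.
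\end{proof}

\begin{rmk}
Some condition on the indices is needed in Corollary~\ref{cor:position}, since crossed products of index $2$ produce every amenable group generated by finitely many involutions. We also note a limitation of Theorem~\ref{thm:cat}: it does not assert that the symmetric representations can be chosen to generate an infinite category. We do not know whether that is always possible.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{BH} D. Bisch and U. Haagerup, \emph{Composition of subfactors: new examples of infinite depth subfactors}, Ann. Sci. \'Ecole Norm. Sup. \textbf{29} (1996).

\bibitem{BN} D. Bisch and R. Nicoara, \emph{Nonisomorphic hyperfinite subfactors with the same Jones index and $A_\infty$ principal graphs}, arXiv:2612.45099.

\bibitem{DR} S. Doplicher and J. E. Roberts, \emph{A new duality theory for compact groups}, Invent. Math. \textbf{98} (1989).

\bibitem{EGNO} P. Etingof, S. Gelaki, D. Nikshych, and V. Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.

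\bibitem{ENO} P. Etingof, D. Nikshych, and V. Ostrik, \emph{On fusion categories}, Ann. of Math. \textbf{162} (2005).

\bibitem{GK} R. Gohm and C. K\"ostler, \emph{Noncommutative independence from characters of the infinite symmetric group}, arXiv:1005.5726.

\bibitem{HI} F. Hiai and M. Izumi, \emph{Amenability and strong amenability for fusion algebras with applications to subfactor theory}, Internat. J. Math. \textbf{9} (1998).

\bibitem{IMP} M. Izumi, S. Morrison, and D. Penneys, \emph{Quotients of $A_2 * T_2$}, Canad. J. Math. \textbf{68} (2016).

\bibitem{J} V. F. R. Jones, \emph{Index for subfactors}, Invent. Math. \textbf{72} (1983).

\bibitem{KRVV} D. Kyed, S. Raum, S. Vaes, and M. Valvekens, \emph{$L^2$-Betti numbers of rigid C$^*$-tensor categories and discrete quantum groups}, arXiv:1701.06447.

\bibitem{L} Z. Liu, \emph{Composed inclusions of $A_3$ and $A_4$ subfactors}, Adv. Math. \textbf{279} (2015).

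\bibitem{Mo} J. T. Moore, \emph{Fast growth in the F{\o}lner function for Thompson's group $F$}, Groups Geom. Dyn. \textbf{7} (2013).

\bibitem{Mu} M. M\"uger, \emph{On the structure of modular categories}, Proc. London Math. Soc. \textbf{87} (2003).

\bibitem{NY} S. Neshveyev and M. Yamashita, \emph{Drinfeld center and representation theory for monoidal categories}, Comm. Math. Phys. \textbf{345} (2016), arXiv:1501.07390.

\bibitem{Oz} N. Ozawa, \emph{A functional analysis proof of Gromov's polynomial growth theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem{PP1} M. Pimsner and S. Popa, \emph{Entropy and index for subfactors}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986).

\bibitem{PP2} M. Pimsner and S. Popa, \emph{Finite dimensional approximation of pairs of algebras and obstructions for the index}, J. Funct. Anal. \textbf{98} (1991).

\bibitem{Po1} S. Popa, \emph{Classification of amenable subfactors of type II}, Acta Math. \textbf{172} (1994).

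\bibitem{Po2} S. Popa, \emph{Some properties of the symmetric enveloping algebra of a subfactor, with applications to amenability and property T}, Doc. Math. \textbf{4} (1999).

\bibitem{PSV} S. Popa, D. Shlyakhtenko, and S. Vaes, \emph{Cohomology and $L^2$-Betti numbers for subfactors and quasi-regular inclusions}, arXiv:1511.07329.

\bibitem{Sh} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000).

\bibitem{WW} J. Wan and J. Wu, \emph{A half-line of indices of irreducible subfactors of the hyperfinite II$_1$ factor}, arXiv:2612.20589.

\bibitem{Wa} A. Wassermann, \emph{Coactions and Yang--Baxter equations for ergodic actions and subfactors}, Operator algebras and applications, Vol. 2, Cambridge Univ. Press, 1988.

\bibitem{Wo} S. L. Woronowicz, \emph{Differential calculus on compact matrix pseudogroups (quantum groups)}, Comm. Math. Phys. \textbf{122} (1989).

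\bibitem{Y} M. Yamashita, \emph{On subfactors arising from asymptotic representations of symmetric groups}, arXiv:0912.0820.

\end{thebibliography}

\end{document}
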